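# The dense interacting Bose gas generically has no long loops and no condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The interacting Bose gas is an ensemble of Brownian loops, and Bose–Einstein condensation is expected to show in the appearance of long loops. It has been conjectured that, in dimensions $d\ge3$ and at fixed temperature, long loops carry a positive fraction of the particles at all sufficiently high densities. We prove that this fails for an open and dense set of continuous repulsive pair potentials of finite range, also within the class of radially non-increasing ones. For these potentials, in the thermodynamic limit at high density $\rho$, the loop lengths have exponential tails and the condensate fraction is zero. The temperature may be as low as a constant times $(\log\rho)/\rho$.

The result follows from a criterion that applies to every continuous repulsive potential of finite range. Long loops or condensation can persist to arbitrarily high densities only if some ground state of a classical quadratic energy has an unbounded connected set on which a particle can be added at no cost. We show that generically no such set exists. The proof uses no information about crystalline order.

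## 1. Long loops at high density: the question

Feynman [F53] proposed to understand Bose–Einstein condensation (BEC) through the loops of the path-integral representation, which was made rigorous by Ginibre [G70]. Adams, Collevecchio and König [ACK11] rewrote the gas as a marked Poisson point process and began a programme of deciding the presence of long loops from a variational formula for the free energy. Collin, Jahnel and König [CJK22] obtained such a formula at all densities for a version with boxes in place of loops. König [K26] has since obtained one for the Bose gas itself.

The target of this programme is the following conjecture, see [CJK22, Sections 1 and 2.4] and [K26, Section 1]. In $d\geq3$, at fixed temperature, a positive fraction of the particles lies in long loops as soon as the density $\rho$ is large enough. In its sharper form, the short loops saturate at a finite density $\rho_{\rm c}$, and the excess $\rho-\rho_{\rm c}$ goes into long loops.

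For the ideal gas this is true, and by scaling, high density and low temperature are the same regime. With a fixed interaction they are different regimes. Condensation of the dilute three-dimensional gas at low temperature has recently been proved [O26a, O26b]. The present paper is about high density, and it answers the question for generic potentials, in the negative.

Our results have two parts.

1. We attach to each potential $v$ a classical variational problem for measures on $\mathbb R^d$. We call $v$ *caging* if no ground state of this problem offers an unbounded channel of zero energy to an additional particle. For every caging potential, the dense quantum gas has neither long loops nor a condensate (Theorem 2.2).
2. The caging potentials form an open and dense set (Theorem 2.3).

Two difficulties have to be overcome. First, the arrangement of the particles at high density is unknown, and finding it is an instance of the crystallisation problem. We avoid it by proving a property of *all* classical ground states, periodic or not. Second, a long loop cannot be removed by changing the configuration locally, so the usual Peierls argument does not apply. We instead cut short pieces out of the loops, leave the ends open, and bound the weight of the open configurations by Hölder's inequality for traces.

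Section 2 introduces the model and states the results. Section 3 discusses their scope and the literature. Section 4 treats the classical problem. Section 5 contains operator estimates for a short time interval, Section 6 the Peierls estimate, and Section 7 completes the proofs.

## 2. The interacting Bose gas, and main results

### 2.1. The model

Fix $d\ge1$. We write $B(x,r)$ for the closed ball and $B_r=B(0,r)$. Let $\mathcal V$ be the set of continuous radial functions $v\colon\mathbb R^d\to[0,\infty)$ with $v(0)>0$ and $v(x)=0$ for $|x|\ge1$, equipped with the supremum norm. On the torus $\Lambda=\mathbb R^d/L\mathbb Z^d$ consider

$$H_{N,L}=-\sum_{i=1}^N\Delta_i+\sum_{1\le i<j\le N}v(x_i-x_j),$$

acting on symmetric wave functions. Let $\mathbb W^t_{x,y}$ be the unnormalised bridge measure from $x$ to $y$ in time $t$, for Brownian motion on $\Lambda$ with generator $\Delta$. The partition function at inverse temperature $\beta$ is

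$$Z_{N,L}=\frac1{N!}\sum_{\pi\in\mathfrak S_N}\int_{\Lambda^N}{\rm d}x\int\bigotimes_{i=1}^N\mathbb W^\beta_{x_i,x_{\pi(i)}}({\rm d}w_i)\,\exp\Big(-\sum_{i<j}\int_0^\beta v(w_i(t)-w_j(t))\,{\rm d}t\Big).$$

Normalising gives a probability measure $\mathbb P_{N,L}$. The paths $w_i$ are the *legs*. They join into *loops*, one for each cycle of $\pi$, and the *length* of a loop is its number of legs, or particles. Let $\mathfrak N_{>k}$ be the number of particles in loops of length larger than $k$.

Let $\lambda_{N,L}$ be the largest eigenvalue of the one-particle density matrix of the Gibbs state, normalised to trace $N$. The kernel of this matrix is nonnegative and shift-invariant, so $\lambda_{N,L}$ is the occupation of the constant function. Following [PO56], BEC means that $\lambda_{N,L}/N$ stays away from zero in the *thermodynamic limit* $L\to\infty$, $N/L^d\to\rho$.

The grand-canonical measure $\mathbb P_{\mu,L}$ is the mixture of the $\mathbb P_{N,L}$ with weights ${\rm e}^{\beta\mu N}Z_{N,L}/\Xi$, where $\Xi$ is the normalisation. Its one-particle density matrix is denoted by $\gamma_{\mu,L}(x,y)$.

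### 2.2. Main result: a criterion for the absence of condensation

For a locally finite measure $\sigma\ge0$ on $\mathbb R^d$ and a compactly supported finite signed measure $\nu$, put

$$W_\sigma=v*\sigma-1,\qquad \mathcal E_\sigma(\nu)=\int W_\sigma\,{\rm d}\nu+\frac12\iint v(x-y)\,\nu({\rm d}x)\,\nu({\rm d}y).\tag{2.1}$$

Thus $\mathcal E_\sigma(\nu)$ is the change of the formal energy $\frac12\iint v\,{\rm d}\sigma\,{\rm d}\sigma-\int{\rm d}\sigma$ when $\sigma$ is replaced by $\sigma+\nu$. One should think of $\sigma$ as the particle configuration divided by the chemical potential.

We call $\sigma$ a *ground state* if $\mathcal E_\sigma(\nu)\ge0$ whenever $\sigma+\nu\ge0$. Adding or removing a little mass shows that a ground state satisfies

$$W_\sigma\ge0\ \text{ on }\mathbb R^d,\qquad W_\sigma=0\ \text{ on }\operatorname{supp}\sigma.\tag{2.2}$$

The closed set $\{W_\sigma=0\}$ is its *contact set*.

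**Definition 2.1.** A potential $v\in\mathcal V$ is *caging* if, for every ground state, all connected components of the contact set are bounded.

**Theorem 2.2 (No long loops and no condensate).** *Let $v\in\mathcal V$ be caging. There are $\rho_0,C,c\in(0,\infty)$, depending only on $v$ and $d$, with the following property. If*

$$\rho\ge\rho_0\qquad\text{and}\qquad\rho^{-3/4}\le\beta\le c\,\rho/\log\rho,\tag{2.3}$$

*then, in the thermodynamic limit,*

$$\limsup\frac1N\,\mathbb E_{N,L}[\mathfrak N_{>k}]\le C{\rm e}^{-ck/\rho}\quad\text{for all }k\in\mathbb N,\tag{2.4}$$

$$\lim\frac{\lambda_{N,L}}N=0.\tag{2.5}$$

Every fixed $\beta$ satisfies (2.3) for all large $\rho$. For comparison, the ideal gas in $d\ge3$ is condensed as soon as $\beta$ exceeds a constant times $\rho^{-2/d}$.

**Theorem 2.3 (Caging is generic).** *The caging potentials form an open and dense subset of $\mathcal V$. The radially non-increasing caging potentials are dense among the radially non-increasing elements of $\mathcal V$.*

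By openness, smooth caging potentials are dense as well, in both classes.

### 2.3. Further results: explicit potentials and exponential decay

For $a>0$, let $n_a$ be the smallest number of Borel sets of diameter at most $a$ that cover $B_1$.

**Proposition 2.4.** *Let $v(x)=\phi(|x|)$ belong to $\mathcal V$. Assume that there are $a,r_0\in(0,1)$ such that*

1. *$\phi$ is constant on $[0,a]$;*
2. *$r\mapsto\phi(r)-Cr^2$ is concave on $[0,\infty)$ for some $C$;*
3. *$\phi'(r_0+)<\phi'(r_0-)$ and $n_a\max_{r\ge r_0}\phi(r)<\phi(0)$.*

*Then $v$ is caging.*

An example in $d=3$ is $\phi(r)=\min\{1,\ 2(1-r)_+,\ 2000(1-r)_+^2\}$. Here $a=\frac12$, $n_a\le7^3$, $r_0=0.999$ and $\phi(r_0)=0.002$.

In the grand-canonical ensemble we also obtain decay in space.

**Theorem 2.5 (Exponential decay).** *Let $v\in\mathcal V$ be caging. There are $\mu_0,L_0,C,c_0\in(0,\infty)$ such that, for*

$$\mu\ge\mu_0,\qquad \mu^{-4/5}\le\beta\le c_0\,\mu/\log\mu,\qquad L\ge L_0,\tag{2.6}$$

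*and all $x,y\in\Lambda$ and $r>0$,*

$$\mathbb P_{\mu,L}\big(\text{some loop that meets }B(x,1)\text{ has diameter}\ge r\big)\le C{\rm e}^{-r},$$

$$\int_{B(x,1)}\int_{B(y,1)}\gamma_{\mu,L}(x',y')\,{\rm d}y'\,{\rm d}x'\le C\mu\,{\rm e}^{-|x-y|}.$$

### 2.4. On the phase transition

By (2.4), for a caging potential the density of particles in short loops equals $\rho$ for all large $\rho$. Hence the conjecture of Section 1 fails generically, and so does saturation at a finite density.

This does not mean that the gas never condenses. The main theorem of [O26b] says the following. Let $d=3$, and let $v\ge0$ be bounded, measurable, radial, of finite range and not almost everywhere zero. Then there are $\rho_*,c_*>0$ such that $\liminf\lambda_{N,L}/N\ge c_*$ in the thermodynamic limit whenever $\rho<\rho_*$ and $1/\beta\le\rho^2$. Combining this with Theorem 2.2 gives:

**Corollary 2.6.** *Let $d=3$, let $v$ be caging and let $\beta\ge4/\rho_*^2$. The set of densities at which BEC occurs contains $[\rho_*/2,\rho_*)$ and is bounded.*

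## 3. Discussion

### 3.1. Scope of the results

Theorem 2.2 is a necessary condition on any $v\in\mathcal V$. If the gas has long loops or a condensate along a sequence of densities tending to infinity, at one fixed temperature, then the contact set of some ground state has an unbounded component. Potentials with nonnegative Fourier transform meet this condition: Lebesgue measure divided by $\int v$ is a ground state with contact set $\mathbb R^d$. We make no claim for them. Theorem 2.3 shows that they are nowhere dense in $\mathcal V$.

Genericity refers to the supremum norm, and $\rho_0$ is neither explicit nor uniform in $v$. We do not treat discontinuous potentials, such as hard or penetrable spheres, nor zero temperature.

High density need not force condensation in the box version of [CJK22] either. We use the notation of that paper for this paragraph only. If $\rho_{\rm c}<\infty$, then Step 1 of [CJK22, Section 6.4] gives $\chi(\rho)\ge\bar v(\rho-\rho_{\rm c})^2$ for $\rho\ge\rho_{\rm c}$. Suppose that $\hat v(p)=\sum_xv(x)\cos(p\cdot x)<0$ for some $p$. Insert into [CJK22, Lemma 2.3] the Poisson field of one-point marks with intensity $\rho(1+\cos(p\cdot x+\vartheta))$, where $\vartheta$ is uniform on $[0,2\pi)$. This gives $\chi(\rho)\le(\bar v+\frac12\hat v(p))\rho^2+O(\rho\log\rho)$. Hence $\rho_{\rm c}=\infty$ for such $v$, even if $\sum_kkq_k<\infty$.

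### 3.2. Literature remarks

Penrose and Onsager [PO56] argued that a solid should have no condensate. For soft-core bosons, an insulating cluster phase at high density is seen in simulations [SMB11]. Absence of condensation is proved in the continuum at small fugacity [G70] and for dilute gases above the critical temperature [SU09, NNSS26]. It is also proved for Mott insulators on a lattice [ALSSY04, FFU06], where the cages are built into the model. In the opposite direction, the preprint [S23] states condensation at high density for potentials with nonnegative Fourier transform. We know of no published result that excludes long loops at high density for an open set of pair potentials.

The classical energy (2.1) was studied as a high-density limit by Sütő [S11]. Lewin and Nam [LN23] study the analogous notion of ground state for the Gross–Pitaevskii functional. They prove that the constant ceases to be a ground state at high density if $\hat v$ changes sign. Flatness of a potential at the origin is known to produce discrete minimisers [CFP17], and the cost-free concentration of mass in Section 4.2 goes back to [MS65].

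Several of our tools are borrowed. Hölder's inequality in imaginary time was used for Peierls estimates by Fröhlich and Lieb [FL78]. The conjugation in Lemma 5.5 is that of Koma and Tasaki [KT92]. Lemma 5.3 is a superstability estimate in the tradition of [Ru70, P84], with explicit dependence on $\mu$. Exponential moments are also obtained by integrating a first-moment bound along a tilt in [O26b].

## 4. The classical problem: proofs of Theorem 2.3 and Proposition 2.4

### 4.1. Uniform cages

Call $\sigma$ *$R$-stable* for $v$ if $\mathcal E_\sigma(\nu)\ge-1/R$ for every $\nu$ that is supported in $B_R$, has total variation at most $R$, and satisfies $\sigma+\nu\ge0$.

**Lemma 4.1.** *Let $v$ be caging. The following holds for all sufficiently large $R$. If $v'\in\mathcal V$ satisfies $\|v'-v\|_\infty\le1/R$ and $\sigma$ is $R$-stable for $v'$, then there is an open set $\mathcal O$ with $0\in\mathcal O\subset B_R$ and $v'*\sigma-1\ge1/R$ on $\partial\mathcal O$.*

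*Proof.* Suppose that there are counterexamples $(v_n,\sigma_n)$ with $R_n\to\infty$.

**STEP 1.** *A subsequence of $(\sigma_n)$ converges to a ground state of $v$.*

Choose $a,v_0>0$ with $v_n\ge v_0$ on $B_a$ for all large $n$. Let $D\subset B_{R_n}$ have diameter at most $a$ and mass $m=\sigma_n(D)\ge1$. Testing with $\nu=-\sigma_n|_D/m$ gives $-(v_0m-1)+\frac12\|v_n\|_\infty\ge-1$. So the local masses are uniformly bounded. Along a subsequence, $\sigma_n\to\sigma$ vaguely and $v_n*\sigma_n\to v*\sigma$ locally uniformly.

Any $\nu$ admissible for $\sigma$ has the form $\nu^+-g\sigma$, where $0\le g\le1$ has compact support. If $g$ is continuous, then $\nu^+-g\sigma_n$ is admissible for $\sigma_n$ for large $n$, and passing to the limit gives $\mathcal E_\sigma(\nu)\ge0$. General $g$ follow by approximation in $L^1(\sigma)$.

**STEP 2.** *There is a bounded open $\mathcal O\ni0$ whose boundary misses the contact set of $\sigma$.*

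Put $Y=\{W_\sigma=0\}\cup\{0\}$. Since $v$ is caging, the component of $0$ in $Y$ lies in the interior of some $B_r$. In the compact space $Y\cap B_r$, this component is an intersection of relatively clopen sets. Hence some relatively clopen $Y'\ni0$ misses $\partial B_r$. The compact set $Y'$ has positive distance from $Y\setminus Y'$, and a small open neighbourhood of $Y'$ serves as $\mathcal O$.

Now $\min_{\partial\mathcal O}W_\sigma>0$, so $\mathcal O$ has the required properties for $(v_n,\sigma_n)$ when $n$ is large. This is a contradiction. $\square$

Ground states of $v'$ and their translates are $R$-stable. So every $v'$ as in the lemma is caging, which proves the openness in Theorem 2.3.

### 4.2. A concave corner creates a barrier

*Proof of Proposition 2.4.* Let $\sigma$ be a ground state. By translation, it suffices to enclose the origin in a sphere that misses the contact set.

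**STEP 1.** *There is $x_0\in\operatorname{supp}\sigma$ with $|x_0|<r_0$.*

By (2.2) and assumption 1, a set of diameter at most $a$ has mass at most $1/\phi(0)$. Assumption 3 then gives $\int_{|x|\ge r_0}v\,{\rm d}\sigma<1$, whereas $v*\sigma(0)\ge1$.

**STEP 2.** *The mass near $x_0$ can be concentrated in one point.*

Put $D=B(x_0,a/2)$ and $m=\sigma(D)>0$. For $x\in D$ let $\nu_x=m\delta_x-\sigma|_D$ and $\sigma_x=\sigma+\nu_x$. If $x\in\operatorname{supp}\sigma$, then $\mathcal E_\sigma(\nu_x)=0$. Indeed, the linear term vanishes by (2.2). The quadratic term vanishes because $v(\cdot-\cdot)$ is constant on $D\times D$ and $\nu_x$ has total mass zero.

Since $\mathcal E_\sigma(\nu_x+\nu)=\mathcal E_\sigma(\nu_x)+\mathcal E_{\sigma_x}(\nu)$, each such $\sigma_x$ is again a ground state. In particular $W_{\sigma_x}\ge0$. Moreover,

$$W_\sigma=\frac1m\int_DW_{\sigma_x}\,\sigma({\rm d}x).\tag{4.1}$$

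**STEP 3.** *$W_\sigma(z)>0$ whenever $|z-x_0|=r_0$.*

We first note that

$$v(y+h)+v(y-h)-2v(y)\le C|h|^2\qquad\text{for }y\in\mathbb R^d,\ |h|\le a/4.\tag{4.2}$$

For $|y|\le a/2$ the left side vanishes. Otherwise, use $0\le|y+h|+|y-h|-2|y|\le C|h|^2$ together with the bound $\phi(s)\le\phi(|y|)+p\,(s-|y|)+C(s-|y|)^2$. This bound follows from assumption 2, with $p$ bounded because $\phi$ is constant near $0$ and near infinity.

Let $e=(z-x_0)/r_0$. The measure $\sigma_{x_0}$ has an atom of mass $m$ at $x_0$. Applying (4.2) to the rest of this measure gives, as $t\downarrow0$,

$$W_{\sigma_{x_0}}(z+te)+W_{\sigma_{x_0}}(z-te)-2W_{\sigma_{x_0}}(z)\le m\big(\phi'(r_0+)-\phi'(r_0-)\big)t+o(t)<0.$$

Since $W_{\sigma_{x_0}}\ge0$, this forces $W_{\sigma_{x_0}}(z)>0$. By continuity, $W_{\sigma_x}(z)>0$ for all $x$ near $x_0$, and (4.1) gives $W_\sigma(z)>0$. $\square$

*Proof of the density in Theorem 2.3.* Approximate the profile of $v$ uniformly by a smooth $\phi\ge0$ that is constant and positive on some $[0,a]$ and vanishes on $[r_0,\infty)$, where $a<r_0<1$. If $v$ is radially non-increasing, take $\phi$ non-increasing. For $0<\varepsilon<\phi(0)/n_a$, the profile

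$$\phi(r)+\varepsilon\min\Big\{1,\frac{(1-r)_+^2}{(1-r_0)^2}\Big\}$$

satisfies the assumptions of Proposition 2.4, and it is non-increasing if $\phi$ is. $\square$

## 5. Estimates for one time slice

In this section $v\in\mathcal V$ is arbitrary, $\mu$ and $L$ are large, and $\beta\ge\mu^{-4/5}$. Constants $C,c$ may change from line to line. They never depend on $\mu$, $\beta$, $L$ or the sets of cells that appear.

### 5.1. Notation

Let $J$ be the smallest even integer with $J\ge\beta\mu^{4/5}$. We divide $[0,\beta]$ into $J$ *slices* of length

$$\tau=\beta/J\in\big[\tfrac13\mu^{-4/5},\,\mu^{-4/5}\big].\tag{5.1}$$

The point of this choice is that $\log\mu\ll\mu\tau\ll1/\tau$.

Fix $\ell\le1/(4\sqrt d)$ such that $v\ge v_0:=v(0)/2$ on $B_{3\sqrt d\,\ell}$. Partition $\Lambda$ into congruent half-open cubes with side length in $[\ell/2,\ell]$, called *cells*. A set $A$ of cells is identified with its union, and $|A|$ is its number of cells.

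We realise Fock space as the $L^2$ space of finite point configurations $\omega$, with the measure $\sum_N\frac1{N!}{\rm d}x_1\cdots{\rm d}x_N$. Let $N_A$ be multiplication by $\omega(A)$. For a cell $q$ put

$$(a_q\Psi)(\omega)=\int_q\Psi(\omega+\delta_x)\,{\rm d}x,\qquad(a_q^*\Psi)(\omega)=\sum_{x\in\omega\cap q}\Psi(\omega-\delta_x).$$

Then $a_q^*a_q\le N_q$ and $a_qa_q^*\le N_q+1$. Let

$$U(\omega)=\sum_{\{x,y\}\subset\omega}v(x-y)-\mu\,\omega(\Lambda),\qquad \mathcal K=\bigoplus_N(H_{N,L}-\mu N),\qquad T={\rm e}^{-\tau\mathcal K}.$$

We write $\|\cdot\|_p$ for Schatten norms, so that $\|T\|_J^J=\Xi$. For fixed $L$, the function $U$ is bounded below by a quadratic in the particle number with positive leading coefficient. This makes all traces below finite.

A *piece* is a path $w\colon[0,\tau]\to\Lambda$. Put $\mathbb W=\iint\mathbb W^\tau_{x,y}\,{\rm d}x\,{\rm d}y$, and let $\Pi=\sum_n\frac1{n!}\mathbb W^{\otimes n}$, viewed as a measure on finite sets $\xi$ of pieces. Write $\xi_t$ for the configuration at time $t$, and $\mathcal U(\xi)=\int_0^\tau U(\xi_t)\,{\rm d}t$. For a functional $F\ge0$ define the operator $T[F]$ by

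$$\langle\Phi,T[F]\Psi\rangle=\int\Pi({\rm d}\xi)\,F(\xi)\,{\rm e}^{-\mathcal U(\xi)}\,\Phi(\xi_0)\Psi(\xi_\tau).$$

The Feynman–Kac formula says that $T[1]=T$. We shall use the Mecke identity

$$\int\Pi({\rm d}\xi)\sum_{I\subset\xi}G(I,\xi\setminus I)=\iint\Pi({\rm d}I)\,\Pi({\rm d}\xi')\,G(I,\xi').\tag{5.2}$$

Write $T'\preceq T''$ if $\langle\Phi,T'\Psi\rangle\le\langle\Phi,T''\Psi\rangle$ for all $\Phi,\Psi\ge0$. Since $J$ is even, $\|T'\|_J^J$ is an integral of a product of kernels. Hence $0\preceq T'\preceq T''$ implies $\|T'\|_J\le\|T''\|_J$.

### 5.2. Cutting out pieces

For $\delta\in(0,1]$, let $\mathfrak n_\delta(w)$ be the largest $n$ for which there are times $t_0<\dots<t_n$ with $|w(t_i)-w(t_{i-1})|\ge\delta$ for all $i$. Distances are measured on the lift of $w$ to $\mathbb R^d$. We call $w$ *$\delta$-slow* if $\mathfrak n_\delta(w)=0$.

A piece is covered by $\mathfrak n_\delta(w)+1$ balls of radius $\delta$. So its diameter is at most $2\delta(\mathfrak n_\delta(w)+1)$, and it visits at most $C(\mathfrak n_\delta(w)+1)$ cells.

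**Lemma 5.1.** *For fixed $\delta$ and small $\tau$, and for all $x,y\in\Lambda$ and $n\ge0$,*

$$\mathbb W^\tau_{x,y}(\mathfrak n_\delta\ge n)\le C\tau^{-d/2}{\rm e}^{-cn/\tau},\qquad\mathbb W\big(w\text{ stays in }B(y,\delta)\big)\ge c.$$

*Proof.* If $\mathfrak n_\delta\ge n$, then one half of $[0,\tau]$ contains at least $n/2$ non-overlapping intervals with displacement at least $\delta/2$. By time reversal we may consider the first half. Bounding the heat kernel for the second half by $C\tau^{-d/2}$ leaves a free Brownian motion. This motion must perform at least $n/2$ successive exits from balls of radius $\delta/4$, each within time $\tau$. Each exit has conditional probability at most ${\rm e}^{-c/\tau}$. For the second bound, start the piece in $B(y,\delta/2)$. $\square$

For $\mathbf q=(q_1,\dots,q_n)$ write $a_{\mathbf q}=a_{q_1}\cdots a_{q_n}$.

**Lemma 5.2 (Cutting).** *Let $g\ge0$ be a function of a piece, and assume that $\int g\,{\rm d}\mathbb W^\tau_{x,y}\le k_{qq'}$ for $x\in q$, $y\in q'$. Put*

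$$F_n(\xi)=\sum_{I\subset\xi,\ |I|=n}{\rm e}^{\mathcal U(\xi)-\mathcal U(\xi\setminus I)}\prod_{w\in I}g(w).$$

*Then*

$$T[F_n]\preceq\frac1{n!}\sum_{\mathbf q,\mathbf q'}\Big(\prod_{i=1}^nk_{q_iq_i'}\Big)\,a_{\mathbf q}^*\,T\,a_{\mathbf q'}.$$

*Proof.* Apply (5.2) and integrate each piece of $I$ with its endpoints fixed. The integrals over the endpoints turn $\Phi$ and $\Psi$ into $(a_{\mathbf q}\Phi)(\xi'_0)$ and $(a_{\mathbf q'}\Psi)(\xi'_\tau)$. $\square$

### 5.3. Particle numbers

**Lemma 5.3.** *There is $C_1=C_1(v,d)$ such that, for every set $A$ of cells and every $\theta\in[0,1]$,*

$$\big\|T^{1/2}{\rm e}^{\theta N_A}T^{1/2}\big\|_J=\big\|{\rm e}^{\theta N_A/2}\,T\,{\rm e}^{\theta N_A/2}\big\|_J\le{\rm e}^{C_1\theta\mu|A|}\,\|T\|_J.\tag{5.3}$$

*In particular,*

$$\mathbb E_{\mu,L}\big[{\rm e}^{\theta N_A(\omega_0)}\big]\le{\rm e}^{C_1\theta\mu|A|},\tag{5.4}$$

*where $\omega_t$ denotes the positions of the legs at time $t$.*

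*Proof.* The two operators in (5.3) have the same nonzero spectrum, and (5.4) follows from (5.3) by Hölder's inequality.

Put $S={\rm e}^{\theta N_A/2}T{\rm e}^{\theta N_A/2}$. Let $\mathbb E^\theta$ be the expectation under $\mathbb P_{\mu,L}$ tilted by $\exp(\theta\sum_{j=0}^{J-1}N_A(\omega_{j\tau}))$. Then

$$\frac{{\rm d}}{{\rm d}\theta}\log\operatorname{Tr}S^J=J\,\mathbb E^\theta[N_A(\omega_0)].$$

It therefore suffices to show that $m:=\max_q\mathbb E^\theta[N_q(\omega_0)]$ is at most $C_1\mu$. We may assume $m\ge1$.

Let $s_i\ge0$ be the eigenvalues of $S$. From $s_is_j^{J-1}\le s_i^J+s_j^J$ we get

$$\operatorname{Tr}(a_q^*Sa_qS^{J-1})\le\operatorname{Tr}\big((a_qa_q^*+a_q^*a_q)S^J\big)\le3m\operatorname{Tr}S^J.$$

By the Cauchy–Schwarz inequality, the same bound holds for $\operatorname{Tr}(a_q^*Sa_{q'}S^{J-1})$. Apply Lemma 5.2 with $n=1$ in the first slice. Commuting ${\rm e}^{\theta N_A/2}$ past $a_q^*$ and $a_{q'}$ costs a factor of at most ${\rm e}$. Thus

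$$\mathbb E^\theta[F_1]\le3{\rm e}\,m\sum_{q,q'}k_{qq'}.\tag{5.5}$$

Let $q$ attain the maximum $m$. Among the pieces of the first slice that start in $q$, let $X$ be the number of $\ell$-slow ones and $Y$ the number of the others.

Since $v\ge0$, every piece satisfies $\mathcal U(\xi)-\mathcal U(\xi\setminus\{w\})\ge-\mu\tau$. Use (5.5) with $g$ the indicator of the pieces counted by $Y$. Lemma 5.1 and (5.1) give

$$\mathbb E^\theta[Y]\le Cm\,\tau^{-d/2}{\rm e}^{\mu\tau-c/\tau}\le m/2.$$

Hence $\mathbb E^\theta[X]\ge m/2$.

Any two pieces counted by $X$ stay within distance $3\sqrt d\,\ell$ of each other. So (5.5), with $g$ the indicator of these pieces, gives

$$\mathbb E^\theta\big[X{\rm e}^{\tau(v_0(X-1)-\mu)}\big]\le Cm\,\tau^{-d/2}.$$

By Jensen's inequality, the left side is at least $\frac m2{\rm e}^{\tau(v_0(m/2-1)-\mu)}$. Therefore $m\le C(\mu+\tau^{-1}\log(1/\tau))\le C_1\mu$. $\square$

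**Lemma 5.4 (The cost of open ends).** *Let $D$ be a product of operators $a_q$ and $a_q^*$, in which $n_q$ factors belong to the cell $q$. Then*

$$\|T^{1/2}D\|_{2J}^2\le\|T\|_J\prod_qn_q!\,(C\mu)^{n_q}.$$

*Proof.* Let $A=\{q\colon n_q\ge1\}$. The operator $DD^*$ commutes with every $N_q$, and

$$DD^*\le\prod_{q\in A}(N_q+n_q)^{n_q}\le{\rm e}^{N_A/\mu}\prod_{q\in A}n_q!\,({\rm e}\mu)^{n_q}.$$

The second inequality uses $x^n\le n!\,\mu^n{\rm e}^{x/\mu}$. Since $\|T^{1/2}D\|_{2J}^2=\|T^{1/2}DD^*T^{1/2}\|_J$, the claim follows from (5.3) with $\theta=1/\mu$. $\square$

### 5.4. Collective motion

Write $\omega(f)=\sum_{x\in\omega}f(x)$.

**Lemma 5.5.** *Let $f$ be smooth, real and supported in a set $A$ of cells. Assume that $s:=\|\nabla f\|_\infty^2\le1/\tau$. Then*

$$\big\|{\rm e}^{-\omega(f)}\,T\,{\rm e}^{\omega(f)}\big\|_J\le{\rm e}^{C_1s\tau\mu|A|}\,\|T\|_J.$$

*Proof.* On each $N$-particle sector the operator equals ${\rm e}^{-\tau\mathcal K_f}$, where $\mathcal K_f={\rm e}^{-\omega(f)}\mathcal K{\rm e}^{\omega(f)}$ is sectorial. The real part of its form is $\mathcal K-\omega(|\nabla f|^2)\ge\mathcal K-sN_A$.

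Let $b_1\le b_2\le\cdots$ be the eigenvalues of $\mathcal K-sN_A$ on this sector. The generator of the $n$-th exterior power of the semigroup has real part at least $b_1+\dots+b_n$. So the product of the $n$ largest singular values of ${\rm e}^{-\tau\mathcal K_f}$ is at most ${\rm e}^{-\tau(b_1+\dots+b_n)}$. Weak log-majorisation implies the corresponding inequality for Schatten norms [Si05, Chapter 1]. Summing over $N$,

$$\big\|{\rm e}^{-\omega(f)}T{\rm e}^{\omega(f)}\big\|_J^J\le\operatorname{Tr}{\rm e}^{-\beta(\mathcal K-sN_A)}=\Xi\,\mathbb E_{\mu,L}\Big[{\rm e}^{s\int_0^\beta N_A(\omega_t)\,{\rm d}t}\Big]\le\Xi\,\mathbb E_{\mu,L}\Big[{\rm e}^{s\tau\sum_{j=0}^{J-1}N_A(\omega_{j\tau})}\Big].$$

The last step is Jensen's inequality over the offset of the time grid, together with invariance under cyclic time shifts. The right side is the $J$-th power of the norm in (5.3) with $\theta=s\tau$. $\square$

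## 6. Cages and a Peierls estimate

From now on $v$ is caging.

### 6.1. Good cells

We fix the parameters in the following order.

- Take $R\ge2$ as in Lemma 4.1, and so large that $R$-stability implies $v*\sigma(0)\ge\frac12$. This is possible, as one sees by testing with $\nu=\delta_0/(2v(0))$. Put $\eta=1/R$ and $\kappa=\eta^2/2$.
- For a cell $q$, let $q^r$ be the union of the cells at distance at most $r$ from $q$, and put $\hat q=q^{R+1}$. Let $M=2C_1+2$, and let $M'$ be $M$ times an upper bound for $|q^{R+4}|$.
- Let $\varpi$ be the modulus of continuity of $v$. Choose $\delta\in(0,\frac14)$ with $(M'+R)R\,\varpi(4\delta)\le\eta/16$.
- Choose a smooth $\tilde v$, supported in $B_1$, with $\|v-\tilde v\|_\infty\le\eta/(32M')$. For each $q$ choose a $\delta$-net $\mathcal Z_q\subset q^R$ with at most $C$ points.

Consider any finite family of legs on $[0,\beta]$, which need not close up into loops. Its restriction to a slice is a set of pieces.

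A *profitable move near $q$* in a slice consists of a set $I$ of pieces that stay in $\hat q$, and of balls $B(y_1,\delta),\dots,B(y_m,\delta)\subset\hat q$, where $|I|+m\ge1$. We require that, at every time of the slice, deleting the particles of $I$ and adding one point anywhere in each ball lowers $U$ by at least $\kappa\mu(|I|+m)$.

The cell $q$ is *bad* if at least one of the following happens, and *good* otherwise.

- **(a)** At the beginning of some slice, some cell of $q^{R+4}$ contains more than $M\mu$ particles.
- **(b)** In some slice, a piece that is not $\delta$-slow visits $q^{R+4}$.
- **(c)** In some slice there is a profitable move near $q$.
- **(d)** For some $z\in\mathcal Z_q$ and some $j<J$, we have $\tilde v*\omega_{j\tau}(z)\le\tilde v*\omega_0(z)-\eta\mu/16$.

**Proposition 6.1.** *Let $\mu$ be large, let $q$ be good and let $x\in q$. Then $v*\omega_0(x)\ge\mu/2$, and there is an open set $\mathcal O$ with $x\in\mathcal O\subset B(x,R)$ whose boundary is not touched by any leg.*

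*Proof.* Let $t$ belong to the slice that begins at $j\tau$, let $z\in\hat q$ and let $|z'-z|\le2\delta$. Since (a) and (b) fail, all pieces that contribute to $v*\omega_t(z')$ or to $v*\omega_{j\tau}(z)$ are $\delta$-slow, and there are at most $M'\mu$ of them. Hence

$$|v*\omega_t(z')-v*\omega_{j\tau}(z)|\le M'\mu\,\varpi(4\delta)\le\eta\mu/16.\tag{6.1}$$

**STEP 1.** *The measure $\sigma=\omega_0/\mu$, recentred at $x$, is $R$-stable.*

Here we identify $B(x,R+2)$ with a ball in $\mathbb R^d$. Suppose that some admissible $\nu=\nu^+-\nu^-$ has $\mathcal E_\sigma(\nu)<-\eta$. Note that $\nu^-\le\sigma$.

Partition $B(x,R)$ into boundedly many sets $D$ of diameter at most $\delta$. For each $D$, delete $\lfloor\mu\nu^-(D)\rfloor$ pieces of the first slice that start in $D$. Also take $\lfloor\mu\nu^+(D)\rfloor$ balls of radius $\delta$ centred at a point of $D$. The total number of deleted pieces and balls is at most $R\mu$.

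At time $t\le\tau$, this move changes $\omega_t$ by $\mu\nu_t$. The measure $\nu_t$ arises from $\nu$ by discarding mass $O(1/\mu)$ and displacing the rest by at most $2\delta$. We have

$$U(\omega)=\tfrac12\iint v\,{\rm d}\omega\,{\rm d}\omega-\big(\mu+\tfrac12v(0)\big)\,\omega(\Lambda).$$

By (6.1), the change of $U$ is therefore

$$\mu^2\mathcal E_{\omega_t/\mu}(\nu_t)+O(\mu)\le\mu^2\big(\mathcal E_\sigma(\nu)+(M'R+R^2)\varpi(4\delta)\big)+O(\mu)\le-\tfrac12\eta\mu^2=-\kappa\mu\cdot R\mu.$$

So the move is profitable, which contradicts the failure of (c).

Stability gives $v*\omega_0(x)\ge\mu/2$. By Lemma 4.1, it also gives an open set $\mathcal O$ with $x\in\mathcal O\subset B(x,R)$ and $v*\omega_0\ge(1+\eta)\mu$ on $\partial\mathcal O$.

**STEP 2.** *No piece touches $\partial\mathcal O$.*

Let $z\in\partial\mathcal O$ and $j<J$. At each of the times $0$ and $j\tau$, replacing $z$ by a nearest net point costs at most $\eta\mu/16$, and replacing $v$ by $\tilde v$ costs at most $\eta\mu/32$. Since (d) fails,

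$$v*\omega_{j\tau}(z)\ge v*\omega_0(z)-\tfrac14\eta\mu\ge(1+\tfrac34\eta)\mu.$$

Suppose that a piece $w$ touches $z$ in the slice that begins at $j\tau$. Then $w$ stays within distance $\delta$ of $z$. By (6.1), deleting it lowers $U$, at every time of the slice, by

$$v*\omega_t(w(t))-v(0)-\mu\ge\tfrac12\eta\mu\ge\kappa\mu.$$

This is again a profitable move, a contradiction. $\square$

Consequently:

$$\text{A continuous concatenation of legs with diameter larger than }2R\text{ visits only bad cells.}\tag{6.2}$$

### 6.2. Bad cells are sparse

To treat the density matrix we must allow open paths. For $K\ge1$ put

$$b_q=a_q\mathbb 1\{N_q\le K\},\qquad X_q=b_q+b_q^*,\qquad X_S=\prod_{q\in S}X_q.$$

The $X_q$ are self-adjoint and have norm at most $2\sqrt K$. They commute, since they act on different tensor factors of Fock space.

The kernel of $X_S$ is a nonnegative measure on pairs of configurations that differ by exactly one point in each cell of $S$. Join the two configurations by legs in all possible ways, and use the weight $\Xi^{-1}{\rm e}^{-\int_0^\beta U(\omega_t)\,{\rm d}t}$. This defines a finite measure $\mathbb Q_S$ on families of legs, with $\mathbb Q_\emptyset=\mathbb P_{\mu,L}$ and total mass $\langle X_S\rangle_{\mu,L}$. Here $\langle\cdot\rangle_{\mu,L}$ is the grand-canonical Gibbs state.

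Under $\mathbb Q_S$ the legs join into loops and open paths. All endpoints of open paths lie in $S$, and each cell of $S$ contains exactly one of them. If $F^{(j)}\ge0$ is a functional of the $j$-th slice, then Hölder's inequality gives

$$\int\prod_{j=1}^JF^{(j)}\,{\rm d}\mathbb Q_S=\frac1\Xi\operatorname{Tr}\big(X_S\,T[F^{(1)}]\cdots T[F^{(J)}]\big)\le(2\sqrt K)^{|S|}\prod_{j=1}^J\frac{\|T[F^{(j)}]\|_J}{\|T\|_J}.\tag{6.3}$$

**Proposition 6.2.** *For every $\varepsilon>0$ there are $\mu_0,c_0,L_0$ such that, under (2.6), for all $K\ge1$ and all sets $S,A$ of cells,*

$$\mathbb Q_S(\text{all cells of }A\text{ are bad})\le(2\sqrt K)^{|S|}\,\varepsilon^{|A|}.$$

*Proof.*

**STEP 1.** *Reduction to one type of badness with prescribed witnesses.*

Choose $A'\subset A$ with $|A'|\ge c|A|$ and mutual distances at least $2R+12$. At least a quarter of the cells of $A'$ are bad for the same reason, and there are at most $4\cdot2^{|A'|}$ choices for the reason and the subset.

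For each cell of this subset fix a *witness*. It consists of the slice or time in question, together with the relevant cell of $q^{R+4}$ in cases (a) and (b), or the point $z$ in case (d). There are at most $CJ\le C\mu^2$ witnesses per cell.

It thus suffices to prove the bound $(2\sqrt K)^{|S|}\mu^{-4n}$ for $n$ separated cells with a prescribed common reason and prescribed witnesses. By (6.3), in cases (a)–(c) this follows from

$$\|T[F]\|_J\le\mu^{-4n}\,\|T\|_J,\tag{6.4}$$

where $F$ is the indicator that $n$ prescribed witnesses occur in one slice.

**STEP 2.** *Case (a).*

Let $P$ be the set of the $n$ crowded cells. Then $T[F]\preceq{\rm e}^{-M\mu n/2}\,{\rm e}^{N_P/2}\,T\,{\rm e}^{N_P/2}$. By (5.3) with $\theta=1$ and the choice of $M$, we get $\|T[F]\|_J\le{\rm e}^{-\mu n}\|T\|_J$.

**STEP 3.** *Case (b).*

Let $P$ be the set of the $n$ cells that must be visited. If $w$ is not $\delta$-slow and visits exactly $i\ge1$ cells of $P$, put $g(w)={\rm e}^{\mu\tau}\mu^{5i}$. Otherwise put $g(w)=0$.

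Taking for $I$ the set of all pieces with $g>0$, and using $v\ge0$, we see that $F\le\mu^{-5n}\sum_{m\ge0}F_m$, with $F_m$ as in Lemma 5.2. We may use there the symmetric numbers

$$k_{qq'}=\mu^{-2}\exp\big(-\operatorname{dist}(q,P)-\operatorname{dist}(q',P)-\operatorname{dist}(q,q')\big).$$

Indeed, for a piece from $q$ to $q'$ with $g>0$ and $\mathfrak n_\delta=l$, each of the three distances is at most $2\delta(l+1)$. By Lemma 5.1, it remains to note that, for large $\mu$,

$${\rm e}^{\mu\tau}\sum_{l\ge1}\mu^{C(l+1)}\,{\rm e}^{6\delta(l+1)}\,C\tau^{-d/2}{\rm e}^{-cl/\tau}\le\mu^{-2}.$$

The row sums $\bar k_q=\sum_{q'}k_{qq'}$ satisfy $\bar k_q\le C\mu^{-2}$ and $\sum_q\bar k_q\le Cn\mu^{-2}$.

For a sequence $\mathbf q$ of $m$ cells, let $\mathbf q!$ be the product of the factorials of the multiplicities of its entries. Lemma 5.4 gives

$$\|a_{\mathbf q}^*Ta_{\mathbf q'}\|_J\le\|T^{1/2}a_{\mathbf q}\|_{2J}\,\|T^{1/2}a_{\mathbf q'}\|_{2J}\le(C\mu)^m\,\frac{\mathbf q!+\mathbf q'!}2\,\|T\|_J.$$

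By the symmetry of $k$,

$$\frac{\|T[F]\|_J}{\|T\|_J}\le\mu^{-5n}\sum_{m\ge0}\sum_{\mathbf q}\frac{\mathbf q!}{m!}\prod_{i=1}^mC\mu\bar k_{q_i}=\mu^{-5n}\prod_q\frac1{1-C\mu\bar k_q}\le({\rm e}\mu^{-5})^n.$$

This proves (6.4).

**STEP 4.** *Case (c).*

Let $P$ be the set of the $n$ cells. For $q\in P$, fix the number $i_q$ of deleted pieces and the number $m_q$ of balls. Put $n_q=i_q+m_q\ge1$ and $\bar n=\sum_qn_q$, and let $F'$ be the indicator that moves with these numbers exist. Define

$$\Theta(\xi')=\int\bigotimes_{q\in P}\mathbb W^{\otimes m_q}({\rm d}Y_q)\ \mathbb 1\{\text{the pieces of }Y_q\text{ stay in }\hat q,\text{ for all }q\}\ {\rm e}^{-\mathcal U(\xi'\cup\bigcup_qY_q)}.$$

The sets $\hat q$ have mutual distance larger than $1$, so the energy gains of the moves add up. Restrict the integral in $\Theta$ to pieces that stay in the balls of the moves, and use Lemma 5.1. This gives

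$$F'(\xi)\,{\rm e}^{-\mathcal U(\xi)}\le\big(C{\rm e}^{-\kappa\mu\tau}\big)^{\bar n}\sum_I\Theta(\xi\setminus I).$$

The sum runs over all $I\subset\xi$ that consist of $i_q$ pieces staying in $\hat q$, for each $q\in P$.

Put $\hat a_q=\sum_{p\subset\hat q}a_p$, $D_-=\prod_q\hat a_q^{\,i_q}$ and $D_+=\prod_q(\hat a_q^*)^{m_q}$. Let $\Phi,\Psi\ge0$. By (5.2) and the heat kernel bound,

$$\langle\Phi,T[F']\Psi\rangle\le\frac{(C\tau^{-d/2}{\rm e}^{-\kappa\mu\tau})^{\bar n}}{\prod_qi_q!}\int\Pi({\rm d}\xi')\,\Theta(\xi')\,\Phi'(\xi_0')\,\Psi'(\xi'_\tau),$$

where $\Phi'=D_-\Phi$ and $\Psi'=D_-\Psi$. By (5.2) again, the last integral equals

$$\Big(\prod_qm_q!\Big)\int\Pi({\rm d}\xi)\,{\rm e}^{-\mathcal U(\xi)}\sum_Y\Phi'\big((\xi\setminus Y)_0\big)\,\Psi'\big((\xi\setminus Y)_\tau\big).$$

Here $Y\subset\xi$ consists of $m_q$ pieces staying in $\hat q$, for each $q\in P$. Bounding the sum of products by the product of the sums, we see that the sum over $Y$ is at most

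$$(D_+\Phi')(\xi_0)\,(D_+\Psi')(\xi_\tau)\Big/\prod_q(m_q!)^2.$$

With $D=D_+D_-$, we have shown that

$$T[F']\preceq\frac{(C\tau^{-d/2}{\rm e}^{-\kappa\mu\tau})^{\bar n}}{\prod_qi_q!\,m_q!}\ D^*\,T\,D.$$

The operator $D$ is a sum of at most $C^{\bar n}$ products as in Lemma 5.4. Hence $\|D^*TD\|_J\le(C\mu)^{\bar n}\,\|T\|_J\prod_qn_q!$. Using $n_q!\le2^{n_q}i_q!\,m_q!$ and summing over all $i_q,m_q$, we obtain

$$\frac{\|T[F]\|_J}{\|T\|_J}\le\Big(\sum_{l\ge1}(l+1)\big(C\mu\tau^{-d/2}{\rm e}^{-\kappa\mu\tau}\big)^l\Big)^n.$$

Since $\mu\tau\ge\frac13\mu^{1/5}$, this proves (6.4) for large $\mu$.

**STEP 5.** *Case (d).*

Let $(j_q,z_q)$ be the $n$ witnesses, put $f_q=-\tilde v(z_q-\cdot)$, and let $\alpha\in(0,1]$. The indicator of the event is at most

$${\rm e}^{-\alpha\eta\mu n/16}\exp\Big(\alpha\sum_q\big[\omega_{j_q\tau}(f_q)-\omega_0(f_q)\big]\Big).$$

The last exponential is a product over the slices. The $j$-th factor corresponds to the operator ${\rm e}^{-\omega(f)}T{\rm e}^{\omega(f)}$ with $f=\alpha\sum_{q\colon j_q\ge j}f_q$. The $f_q$ have disjoint supports, which are contained in at most $Cn$ cells. By (6.3) and Lemma 5.5, the event has measure at most

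$$(2\sqrt K)^{|S|}\exp\big(n\mu\,(-\alpha\eta/16+C\alpha^2\beta)\big).$$

With $\alpha$ a small multiple of $1/(1+\beta)$, the exponential is at most ${\rm e}^{-cn\mu/(1+\beta)}$. Under (2.6) with $c_0$ small, this is at most $\mu^{-4n}$. $\square$

## 7. Proofs of Theorems 2.5 and 2.2

Call two cells adjacent if their closures meet. In this section $\Gamma$ and $\Gamma_i$ range over nonempty connected sets of cells. The number of such sets of given size that contain a given cell grows at most exponentially in the size. So we can fix $\varepsilon\le\frac14$ with

$$\sum_{\Gamma\ni q}\big(\varepsilon\,{\rm e}^{C_1+4}\big)^{|\Gamma|/2}\le1\qquad\text{for every cell }q.\tag{7.1}$$

We apply Proposition 6.2 with this $\varepsilon$. For any state we write $\|D\|_*=\langle D^*D\rangle^{1/2}$. Note that

$$\|a_q-b_q\|_*^2\le\big\langle N_q\mathbb 1\{N_q>K\}\big\rangle.\tag{7.2}$$

### 7.1. Exponential decay: proof of Theorem 2.5

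Let $r>2R$. By (6.2), a loop of diameter at least $r$ that meets $q$ produces a connected set $\Gamma\ni q$ of at least $r$ bad cells. By Proposition 6.2 and (7.1), this has probability at most ${\rm e}^{-2r}$. The first assertion follows.

Now let $q,q'$ have distance $r>2R$. Under $\mathbb Q_{\{q,q'\}}$ an open path joins them. The same argument gives

$$\langle b_q^*b_{q'}\rangle_{\mu,L}\le\langle X_qX_{q'}\rangle_{\mu,L}\le4K{\rm e}^{-2r}.$$

By (5.4) and (7.2), $\|a_q\|_*^2\le C_1\mu$ and $\|a_q-b_q\|_*^2\le{\rm e}^{C_1\mu-K/2}$. Choosing $K=2C_1\mu+4r$ and using the Cauchy–Schwarz inequality, we obtain

$$\int_q\int_{q'}\gamma_{\mu,L}=\langle a_q^*a_{q'}\rangle_{\mu,L}\le C\mu\,{\rm e}^{-r}.$$

For $r\le2R$ this bound follows from $\|a_q\|_*^2\le C_1\mu$. Covering the two unit balls by cells finishes the proof. $\square$

### 7.2. The canonical ensemble: proof of Theorem 2.2

We use the following standard facts, which hold for all $v\in\mathcal V$ [Ru69, Ro71, AN73]; see also [ACK11]. The thermodynamic limit $f(\rho)=-\lim(\beta L^d)^{-1}\log Z_{N,L}$ exists and is convex in $\rho$. Moreover, $\lim(\beta L^d)^{-1}\log\Xi=\sup_{\rho'}(\mu\rho'-f(\rho'))$.

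**STEP 1.** *Choice of $\mu$, and transfer between the ensembles.*

Let $\mu$ be a subgradient of $f$ at $\rho$. Then the particle number $N$ has probability ${\rm e}^{-o(L^d)}$ under $\mathbb P_{\mu,L}$. So every nonnegative operator or random variable $Y$ satisfies

$$\langle Y\rangle_{N,L}\le{\rm e}^{o(L^d)}\langle Y\rangle_{\mu,L}.\tag{7.3}$$

By Jensen's inequality, every random variable $Y\ge0$ satisfies

$$\mathbb E_{N,L}[Y]\le\log\mathbb E_{\mu,L}[{\rm e}^Y]+o(L^d).\tag{7.4}$$

We claim that $\mu$ is comparable to $\rho$. Put $\mu_1=\rho/C_2$ with a large constant $C_2$. For large $\rho$, (2.3) gives $\beta\ge\mu_1^{-4/5}$, so (5.4) applies at $\mu_1$ and yields

$$\mathbb E_{\mu_1,L}[{\rm e}^{N_\Lambda}]\le{\rm e}^{\rho L^d/2}.$$

The left side is increasing in the chemical potential. So $\mu\le\mu_1$ would contradict (7.3) with $Y={\rm e}^{N_\Lambda}$. Hence $\mu\ge\rho/C_2$, and (2.3) implies (2.6) if $\rho_0$ is large and $c$ is small.

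For the opposite bound, Proposition 6.2 gives

$$\mathbb E_{\mu,L}\big[2^{\#\{\text{bad cells}\}}\big]\le\sum_A\varepsilon^{|A|}=(1+\varepsilon)^{\#\{\text{cells}\}}.$$

By (7.4), for large $L$ the expected fraction of good cells under $\mathbb P_{N,L}$ is at least $\frac12$. By Proposition 6.1, each good cell has at least $\mu/(2\|v\|_\infty)$ particles within distance $1$. Hence $\mu\le C\rho$.

**STEP 2.** *Crowded cells.*

Put $\mathfrak R_K=\sum_qN_q\mathbb 1\{N_q>K\}$, evaluated at time $0$. Taking for $A$ the set of cells with $N_q>K$, we see that

$${\rm e}^{\mathfrak R_K/(2\mu)}\le\sum_A{\rm e}^{N_A/\mu-K|A|/(2\mu)}.$$

By (5.4), the expectation of the right side is at most $(1+{\rm e}^{C_1-K/(2\mu)})^{\#\{\text{cells}\}}$. So (7.4) gives

$$\limsup L^{-d}\,\mathbb E_{N,L}[\mathfrak R_K]\le C\mu\,{\rm e}^{-K/(2\mu)}.\tag{7.5}$$

**STEP 3.** *Proof of (2.4).*

A loop of diameter at most $2R$ visits at most $C$ cells, so one of these cells holds at least a fraction $1/C$ of its particles. Hence such loops contribute at most $C\,\mathfrak R_{k/C}$ to $\mathfrak N_{>k}$.

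Let $\mathfrak N'$ be the contribution of the loops with diameter larger than $2R$. Let $\Gamma_1,\Gamma_2,\dots$ be the connected components of the set of cells visited by those of these loops that have length larger than $k$. All these cells are bad, by (6.2). Also $N_{\Gamma_i}>k$ for each $i$, so that

$$\mathfrak N'\le\sum_iN_{\Gamma_i}\le\sum_i(2N_{\Gamma_i}-k).$$

For any set $A$ of cells, the Cauchy–Schwarz inequality, Proposition 6.2 and (5.4) give

$$\mathbb E_{\mu,L}\big[\mathbb 1\{\text{all cells of }A\text{ are bad}\}\,{\rm e}^{N_A/(2\mu)}\big]\le(\varepsilon\,{\rm e}^{C_1})^{|A|/2}.$$

Summing over all families of disjoint connected sets and using (7.1), we get

$$\mathbb E_{\mu,L}\big[{\rm e}^{\mathfrak N'/(4\mu)}\big]\le\exp\Big({\rm e}^{-k/(4\mu)}\sum_\Gamma(\varepsilon\,{\rm e}^{C_1})^{|\Gamma|/2}\Big)\le\exp\big(CL^d\,{\rm e}^{-k/(4\mu)}\big).$$

Together with (7.4) and (7.5), this shows that $\limsup L^{-d}\,\mathbb E_{N,L}[\mathfrak N_{>k}]\le C\mu\,{\rm e}^{-ck/\mu}$. Since $\mu\le C\rho$, (2.4) follows.

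**STEP 4.** *Proof of (2.5).*

Fix $K$. Partition the cells into a bounded number of classes $\mathcal G$, each with mutual distances larger than $2R$.

Let $S\subset\mathcal G$. Under $\mathbb Q_S$ every open path has diameter larger than $2R$, so it visits only bad cells. The cells visited by open paths cover $S$, and each connected component of this set contains at least two cells of $S$. For real $h$ with $2|h|\sqrt K\le\frac12$, Proposition 6.2 therefore gives

$$\Big\langle\prod_{q\in\mathcal G}(1+hX_q)\Big\rangle_{\mu,L}\le\sum_{\{\Gamma_i\}}\prod_i\Big(\varepsilon^{|\Gamma_i|}\sum_{S_i\subset\Gamma_i,\ |S_i|\ge2}(2|h|\sqrt K)^{|S_i|}\Big)\le\exp\Big(4Kh^2\sum_\Gamma(2\varepsilon)^{|\Gamma|}\Big)\le{\rm e}^{CKh^2L^d}.$$

The $X_q$ commute, and ${\rm e}^x\le(1+x){\rm e}^{x^2}$ for $|x|\le\frac12$. With $\bar X=L^{-d}\sum_{q\in\mathcal G}X_q$, we obtain from (7.3) that

$$\big\langle{\rm e}^{hL^d\bar X}\big\rangle_{N,L}\le{\rm e}^{CKh^2L^d+o(L^d)}.$$

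This holds for both signs of $h$ and for arbitrarily small $|h|$. By Chebyshev's inequality, the spectral distribution of $\bar X$ in the canonical state concentrates at $0$. Since $\|\bar X\|\le C\sqrt K$, it follows that $\langle\bar X^2\rangle_{N,L}\to0$.

Put $\bar b=L^{-d}\sum_{q\in\mathcal G}b_q$. The state has a fixed particle number, so $\langle\bar X^2\rangle_{N,L}=\langle\bar b^*\bar b+\bar b\,\bar b^*\rangle_{N,L}$. Hence $\|\bar b\|_*\to0$ for every class.

Finally, $\lambda_{N,L}=L^{-d}\|\sum_qa_q\|_*^2$. By the triangle inequality, (7.2) and the Cauchy–Schwarz inequality,

$$\Big(\frac{\lambda_{N,L}}{L^d}\Big)^{1/2}\le o(1)+L^{-d}\sum_q\|a_q-b_q\|_*\le o(1)+\big(CL^{-d}\,\mathbb E_{N,L}[\mathfrak R_K]\big)^{1/2}.$$

Take the thermodynamic limit and then let $K\to\infty$, using (7.5). This proves (2.5). $\square$
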